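\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{dfn}[lemma]{Definition}
\newtheorem{rk}[lemma]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\mi}{\setminus}
\newcommand{\db}{\bar\partial}

\title{Stable existence of log-symplectic and symplectic structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which closed oriented manifolds of dimension $2n\geq 6$ are log-symplectic, up to connected sums with copies of $S^n\times S^n$. The only obstructions are the known ones, coming from the cohomology ring and from the stable tangent bundle. We prove the analogous statement for symplectic structures, which is a stable form of the existence conjecture of Thurston and Eliashberg. There is no restriction on the fundamental group.
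\end{abstract}

\tableofcontents

\section{Introduction}

A Poisson bivector $\pi$ on a manifold $X^{2n}$ is called log-symplectic if $\pi^n$ meets the zero section transversely, in a non-empty hypersurface $Z$ (\cite{GMP}). Two conditions are known to be necessary for a closed oriented manifold to carry such a structure. The tangent bundle must be stably complex (see \cite{Kla}), and there must be classes $a,b$ of degree $2$ with $b^2=0$ and $a^{n-1}b\neq0$ (Cavalcanti \cite{Cav}, refining M\u{a}rcu\c{t} and Osorno Torres \cite{MO}). Alboresi \cite{Alb} showed that holomorphic curves give further constraints once $Z$ is prescribed. One would like to know whether there are further constraints on $X$ alone.

In dimension $4$ many examples come from achiral Lefschetz fibrations (\cite{Cav}, \cite{CK}). In particular Cavalcanti deduced from \cite{EF} that a simply connected $4$-manifold becomes log-symplectic after a connected sum with $S^2\times S^2$. In higher dimensions one meets a basic difficulty. The hypersurface $Z$ fibers over the circle, and its fibers are closed symplectic manifolds whose symplectic class and stable tangent bundle come from $X$. Any general existence theorem has to produce such manifolds.

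In this paper we solve the problem stably, in all dimensions. Two $2n$-manifolds are \emph{stably diffeomorphic} if they become diffeomorphic after each is summed with some number of copies of $S^n\times S^n$.

\begin{thmA}\label{A}
A closed connected oriented manifold $X$ of dimension $2n\geq6$ is stably diffeomorphic to a log-symplectic manifold if and only if it is stably complex and there are $a,b\in H^2(X;\Q)$ with $b^2=0$ and $a^{n-1}b\neq0$.
\end{thmA}

The same method settles the stable existence problem for symplectic forms.

\begin{thmA}\label{B}
Let $X$ be a closed connected stably complex manifold of dimension $2n\geq4$, and let $a\in H^2(X;\Q)$ satisfy $a^n>0$. There are a closed symplectic manifold $(S,\omega)$ and an $n$-connected normal map $f:S\to X$, normally bordant to the identity, with $[\omega]=f^*a$. In particular $X$ is stably diffeomorphic to a symplectic manifold.
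\end{thmA}

\begin{thmA}\label{C}
Let $X$ be simply connected and $n\geq3$. If $X$ satisfies the conditions of Theorem \ref{A} (respectively \ref{B}), then $X\#r(S^n\times S^n)$ is log-symplectic (respectively symplectic) for infinitely many $r$.
\end{thmA}

Thurston \cite{Thu} conjectured that a closed almost complex manifold with a class $a$ as in Theorem \ref{B} is symplectic. This is false for $n=2$ (\cite{Tau}), and for $n\geq3$ it is Conjecture 6.1 of \cite{Eli}. The closest earlier results that we know are Gompf's realization of all fundamental groups \cite{Gom}, the symplectic forms with a conical singularity of Eliashberg and Murphy \cite{EM}, and the theorem of Fine and Panov \cite{FP} that every closed oriented even-dimensional manifold receives a map of positive degree from a symplectic one. We do not prove the conjecture itself: we do not bound $r$, and the construction changes the stable complex structure.

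The proof is by induction on the dimension. Given a symplectic divisor, the theorem of \cite{EM} extends the form to the complement of finitely many balls. Their boundaries can be taken to be open books whose monodromy is a commutator, and these become fillable when a handle is added to the discs normal to the binding. To add the handle along a whole divisor we take a fiber product with a degree-one map $Q\to\C\PP^n$, where $Q$ is a symplectic manifold of a kind that we call a \emph{tower}. In general this changes the Pontryagin classes, by an amount that depends on the degree of a Donaldson divisor and so cannot be compensated in advance.

The main point is therefore to find a tower of positive genus which is normally bordant to $\C\PP^n$ (Theorem \ref{neutral}). This rests on a count. A hypersurface of degree $d$ in $\C\PP^m$ can pass through about $d^m$ singularities of a fixed type, while adding handles along it changes the Pontryagin character in degree $4i$ only by about $d^{2i}$.

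\paragraph{Outline of the paper.}
Section \ref{s2} collects the results that we quote. In section \ref{s3} we show that certain fiber products are symplectic. In section \ref{s4} we create and remove the singularities. Section \ref{s5} constructs the towers, and section \ref{s6} contains the proofs of the three theorems. In the appendix we prove a version of Donaldson's theorem with a concave boundary.

\section{Preliminaries}\label{s2}

\paragraph{Conventions.}
We write $\PP^m$ for $\C\PP^m$. A map is $r$-connected if it is bijective on $\pi_j$ for $j<r$ and onto for $j=r$, and a pair is $r$-connected if the inclusion is. A space is $(r-1)$-connected if its map to a point is $r$-connected. The word \emph{homologically} means that integral homology is used instead.

A \emph{symplectic divisor} is a symplectic submanifold cut out transversely by a section of a complex line bundle, which induces the symplectic coorientation. A \emph{prequantum form} on a Hermitian line bundle $L$ is a symplectic form $\omega$ together with a unitary connection of curvature $-i\omega$. Near a concave boundary we require $L$ to be trivialized so that the connection is $d-i\lambda$, where $\lambda$ is the Liouville form.

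\paragraph{Cycles.}
Let $K$ be a connected space with the homotopy type of a complex with finite skeleta, and let $E$ be a stable complex vector bundle on $K$. A \emph{cycle} is a compact manifold $M^{2m}$ with a map $h:M\to K$ and a stable isomorphism of real bundles $TM\cong h^*E$. Bordisms carry the same data. A cycle is \emph{complex} if it is given an almost complex structure and a homotopy of the isomorphism to a complex linear one. Given a line bundle $L$ on $K$, a \emph{symplectic cycle} is a complex cycle with a prequantum form on $h^*L$ taming the almost complex structure. We use three standard facts.
\begin{itemize}
\item[(C1)] Let $M$ be a connected cycle which is complex near $\partial M$. The only obstruction to extending this structure is an integer $o(M)$, additive under gluing. If $M$ is closed then $2o(M)=\chi(M)-c_m(h^*E)[M]$ (see \cite{Kah}).
\item[(C2)] The transverse zero set $D\subset M$ of a section of $h^*L$ is a cycle for $E-L$. Every bordism of $D$ extends to a bordism of $M$: attach the disc bundle of $L$ over it to $M\times[0,1]$. The same holds for a regular fiber of $\beta\circ h$, where $\beta:K\to S^2$ is a fibration, regarded as a cycle over the fiber $K_0$ of $\beta$.
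\item[(C3)] For $m\geq2$, surgeries in the interior make $h$ $m$-connected (\cite{Wal}, Chapter 1).
\end{itemize}

\paragraph{Normal invariants.}
Closed degree-one cycles over $\PP^m$, with bundles $T\PP^m+\eta$, are classified up to bordism by their normal invariants in the finitely generated abelian group $[\PP^m,G/U]$ (see \cite{MM}). The sum is given by the transverse fiber product, and restriction to $\PP^{m-1}$ by the transverse preimage. Forgetting the complex structure of $\eta$ gives the usual normal invariant in $[\PP^m,G/O]$.

Write the $2i$-th power sum of the Chern roots of $\eta$ as $v_i\,c_1(\OO(1))^{2i}$, and let $v=(v_i)_{1\leq i\leq m/2}$. The maps $G/U\to BU$ and $G/O\to BO$ are rational equivalences. Hence a normal invariant has finite order in $[\PP^m,G/O]$ if $v=0$. For the same reason, every element of $[\PP^{m-1},G/U]$ has a multiple that extends to $\PP^m$.

\begin{thm}[Kreck \cite{Kre}, Theorems C and D]\label{kreck}
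Let $n\geq2$. Two closed $2n$-manifolds with normally bordant $n$-connected normal maps to the same manifold are stably diffeomorphic. They are diffeomorphic if moreover $n\geq3$, they are simply connected, they have the same Euler characteristic, and one of them splits off $S^n\times S^n$.
\end{thm}

\paragraph{Cobordisms and sums.}
\begin{thm}[Eliashberg--Murphy \cite{EM}]\label{em}
Let $W^{2m}$, $m\geq2$, be a connected almost symplectic cobordism between non-empty contact manifolds. Suppose that some component of the negative boundary is overtwisted and, if $m=2$, that so is some component of the positive boundary. Then the almost symplectic structure is homotopic relative to the boundary to a Liouville cobordism structure.
\end{thm}

We also use Gompf's symplectic sum along symplectomorphic divisors with opposite normal bundles. If two further divisors meet these transversely and positively, in the same symplectic submanifold, they can be summed at the same time (\cite{Gom}, Theorem 1.4).

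\section{Flags and joins}\label{s3}

\begin{dfn}
A \emph{chain} on a manifold $W$ is a sequence $x=(x_0,\dots,x_m)$ of sections of complex line bundles. We put $W^{(r)}=\{x_0=\dots=x_{r-1}=0\}$, and say that $x_i$ is \emph{active} at the points of $W^{(i+1)}$. A \emph{flag} is a chain of sections of a single bundle with no common zero. A \emph{configuration} on a compact symplectic manifold is a finite set of chains such that, for some tame $J$, the derivatives of the active sections at each point are complex linear and independent. Its \emph{strata} are the intersections of the submanifolds $W^{(r)}$ of the various chains. We require them to be transverse to $\partial W$.
\end{dfn}

One may alter $x_i$ freely away from $W^{(i)}$. A single chain in which each $W^{(r+1)}$ is a symplectic divisor of $W^{(r)}$ becomes a configuration, for a compatible $J$, once each $x_r$ is extended off $W^{(r)}$ with zero derivative in the symplectic normal directions.

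\begin{rk}\label{adjust}
To obtain a configuration it suffices that the normalized active derivatives be uniformly independent, with sufficiently small antilinear parts. Indeed, an almost complex structure near $J$ is given by a small map $\Lambda^{1,0}\to\Lambda^{0,1}$, and complex linearity of a covector is an affine condition on this map. Near a point $p$ impose it for all the sections active at $p$, and patch with a partition of unity.
\end{rk}

Let $W$ and $Q$ carry flags $(x_0,\dots,x_m)$ and $(y_m,\dots,y_0)$; note the order of the second. Assume that one of the two manifolds is closed. For small $\varepsilon>0$ their \emph{join} is
\[
W*Q=\{(p,q):[x_0(p):\dots:x_m(p)]=[y_0(q):\varepsilon^{-1}y_1(q):\dots:\varepsilon^{-m}y_m(q)]\}.
\]
The bundles of the two flags are isomorphic over $W*Q$. We put $Q_r=\{y_m=\dots=y_{r+1}=0\}$, and denote by $B_r$ the complement in $Q_r$ of an open tubular neighbourhood of $Q_{r-1}$.

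\begin{lemma}\label{join}
Suppose that the two flags belong to configurations. For small $\varepsilon$ the join is a transverse fiber product and a symplectic submanifold of $W\times Q$. The remaining chains of $W$ and $Q$ form a configuration on it. The isomorphism $T(W*Q)\oplus x^*T\PP^m\cong TW\oplus TQ$ is canonically homotopic to a complex linear one. All of this is compatible with restriction to the strata of the remaining chains.
\end{lemma}
\begin{proof}
The equations of the join are $x_iy_j=\varepsilon^{j-i}x_jy_i$. Consider a sequence of solutions converging to $(p,q)$ as $\varepsilon\to0$. Let $l$ be the least index with $x_l(p)\neq0$, and $k$ the greatest with $y_k(q)\neq0$. The equation with $(i,j)=(l,k)$ shows that $k\leq l$. In terms of $\xi_i=x_i/x_l$ and $w_i=y_i/y_k$ the join is given by
\begin{gather*}
\xi_i=\varepsilon^{k-i}\xi_kw_i\quad(i<k),\qquad w_i=\varepsilon^{i-l}w_l\xi_i\quad(i>l),\\
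\xi_iw_l=\varepsilon^{l-i}w_i\quad(k\leq i<l).
\end{gather*}
The differentials of the first two groups converge to $d\xi_i$ and $dw_i$. The third group consists of holomorphic equations in the other active variables $\xi_k,\dots,\xi_{l-1},w_{k+1},\dots,w_l$. Its differentials are independent, because $w_l\neq0$.

Hence the equations are transverse, and the conormal spaces subconverge to a complex subspace of the span of the active derivatives of $x$ and $y$ at $(p,q)$. So the tangent spaces become uniformly close to complex subspaces, and the join is symplectic. The active derivatives of the other chains are independent modulo that span, so Remark \ref{adjust} applies. Finally, the argument remains valid while $\nabla x$ and $\nabla y$ are deformed linearly to their complex linear parts, and this gives the homotopy.
\end{proof}

\begin{lemma}\label{conn}
Suppose that for each $r\geq1$ the pair $(W^{(r)},W^{(r+1)})$ is $(i_r-1)$-connected and $B_r$ is $(j_r-1)$-connected, where $i_r+j_r\geq w$. If $Q_0$ is a point, then $W*Q\to W$ is $w$-connected. If $Q_0$ is empty, then $W*Q$ maps $w$-connectedly to a regular neighbourhood of $W^{(1)}$. The same statements hold homologically.
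\end{lemma}
\begin{proof}
Decompose $W$ into blocks $A_r\times D^{2r}$. Here $A_r$ is the complement in $W^{(r)}$ of a tubular neighbourhood of $W^{(r+1)}$, and the disc has coordinates $\xi_i=x_i/x_r$, $i<r$, and a small radius $\delta_r$. We choose the blocks in order of decreasing $r$, so that the union $N_r$ of those of index $\geq r$ is a regular neighbourhood of $W^{(r)}$, and the $r$-th block meets $N_{r+1}$ in a union of discs $\{\mathrm{pt}\}\times D^{2r}$.

Over the $r$-th block the equations read $\xi_i=\varepsilon^{r-i}y_i/y_r$ for $i<r$, and $y_i=\varepsilon^{i-r}y_rx_i/x_r$ for $i>r$. After eliminating $\xi$, the latter are a $C^1$-small perturbation of $y_i=0$, since $y_r\,d\xi$ is bounded. The inequality $|\xi|\leq\delta_r$ removes a thin tubular neighbourhood of $Q_{r-1}$ from $Q_r$. So the preimage of the block is diffeomorphic over $A_r$ to $A_r\times B_r$.

Assume inductively that the preimage of $N_{r+1}$ maps $w$-connectedly to $N_{r+1}$. By a pushout, the preimage of $N_r$ maps $w$-connectedly to a space homotopy equivalent to
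\[
W^{(r+1)}\cup_{W^{(r+1)}\times B_r}(W^{(r)}\times B_r).
\]
One recovers $W^{(r)}\simeq N_r$ from it by attaching the cells of $(W^{(r)},W^{(r+1)})\times(\mathrm{Cone}\,B_r,B_r)$, which can be taken of dimension $>w$. The homological version follows from the K\"unneth formula. The block $r=0$ changes nothing if $Q_0$ is a point, and has empty preimage if $Q_0$ is empty.
\end{proof}

\section{Manifolds with ends}\label{s4}

\subsection{Open books}

A \emph{Liouville bundle} is a bundle with compact fiber $P^{2m-2}$, trivial near $\partial P$, with a $1$-form $\vartheta$ that makes each fiber a Liouville domain and is pulled back from $P$ near $\partial P$. Let $\mathcal T$ be such a bundle over the circle. Let $\Sigma$ be a surface bounding that circle, with a Liouville form $\lambda_\Sigma$ which is large along $\partial\Sigma$. After rounding corners, $\vartheta+\lambda_\Sigma$ is a contact form on
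\[
Y(\Sigma)=\mathcal T\cup(\partial P\times\Sigma),
\]
and the same formula defines a Liouville form on a collar. By Gray's theorem the contact structure does not change if $\lambda_\Sigma$ is multiplied by $t\geq1$. If $\mathcal T$ extends to a Liouville bundle $\cP$ over $\Sigma$, then $(\cP,\vartheta+t\lambda_\Sigma)$ is a Liouville filling of $Y(\Sigma)$ for large $t$. In dimension $3$ these are the spinal open books of \cite{LVW}; for their fillings by means of commutators see \cite{BV}.

The manifold $Y(D^2)$, with a multiple of the standard form on $D^2$, is an ordinary contact open book. We write $\sigma$ for the projection of its collar to $\C\supset D^2$. An \emph{end} of a symplectic manifold is a concave boundary component whose collar is, up to a constant factor, the outer collar of some $Y(D^2)$. A concave boundary contactomorphic to $Y(D^2)$ becomes an end after attaching a piece of symplectization. A flag is \emph{adapted} to an end if it equals $(\sigma,1,0,\dots,0)$ near it.

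\paragraph{The standard end.}
Let $m\geq2$, and let $\varrho$ be a cut-off function on the unit ball of $\C^m$, equal to $1$ near the origin. For $c$ in a small ball $\mathcal U\subset\C^2$ put
\[
P_c=\{z_1^3+z_2^2+\dots+z_m^2+\varrho(z)(c_1z_1+c_0)=0\}.
\]
Over the complement of the discriminant this is a Liouville bundle, whose fiber is the $A_2$ Milnor fiber. The fundamental group of that complement is the braid group on three strands, and its generators $\tau_1,\tau_2$ act by the two standard Dehn twists (\cite{KS}).

For a map $\gamma:\Sigma\to\mathcal U$ let $\cP(\gamma)\subset\C^m\times\Sigma$ be the pulled back family. For generic $\gamma$ it is a smooth hypersurface, stably framed by its equation and by a framing of $\Sigma$. Since $\mathcal U$ is convex, its framed bordism class relative to the boundary depends only on $\gamma$ near $\partial\Sigma$.

Fix $\gamma_0:D^2\to\mathcal U$, radially constant near the boundary, which meets the discriminant transversely in two non-zero points with monodromies $\tau_1^{-1}$ and $\tau_2$. Then $\cP(\gamma_0)$ is a ball, as the two Lefschetz handles cancel the two handles of $P\times D^2$. We call an end \emph{standard} if it is modelled on the open book $\partial\cP(\gamma_0)$. This is a negative stabilization, hence overtwisted (\cite{CMP}). On a cycle $V$ with standard ends we require $h$ to be constant, and the bundle data to be given by the above framing, near each end. Gluing in the balls then gives a closed cycle $V^+$.

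The braid relation gives
\begin{equation}\label{comm}
\tau_1^{-1}\tau_2=[\tau_1^{-1},\tau_1\tau_2].
\end{equation}
So if $\Sigma$ has positive genus, the boundary loop of $\gamma_0$ extends to a map $\gamma_1:\Sigma\to\mathcal U$ that misses the discriminant and is onto the braid group.

We can now compute that
\begin{equation}\label{defect}
o(\cP(\gamma_0))=(-1)^m .
\end{equation}
The obstruction is concentrated at the two critical points, so it does not change when $\gamma_0$ is composed with a map $\Sigma\to D^2$ collapsing a handle to the origin. The resulting cycle is bordant relative to the boundary to the complex cycle $\cP(\gamma_1)$, and its Euler characteristic is larger by $2(-1)^m$. Now apply (C1).

\subsection{Creating ends}

Let $M^{2m}$, $m\geq2$, be a closed cycle over $K$. We consider two situations.
\begin{itemize}
\item[(a)] The transverse zero set $D$ of a section of $h^*L$ is a symplectic cycle, and $D\to K$ is $(m-2)$-connected. We put $F=\emptyset$.
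\item[(b)] We are given a fibration $\beta:K\to S^2$, a regular fiber $F$ of $\beta\circ h$, and the transverse zero set $D$ of a section of $h^*(L\otimes\beta^*\OO(-1))$. Both are symplectic cycles, and $D\cap F$ is a symplectic divisor in each, on which their structures agree. The maps $D\to K$ and $F\to K_0$ are $(m-2)$-connected, and $D\cap F\to K_0$ is $(m-3)$-connected.
\end{itemize}

\begin{prop}\label{create}
In both situations $M$ is bordant, relative to $D\cup F$ and without introducing new zeros of the sections, to $V^+$ for a symplectic cycle $V$ with standard ends. The structure of $V$ extends those of $D$ and $F$, and $V^+\to K$ is $m$-connected.
\end{prop}
\begin{proof}
\emph{Step 1: a concave neighbourhood.} Give a neighbourhood $F\times D^2$ of $F$ the product structure. By the symplectic neighbourhood theorem in $D$, we may assume that $D$ meets it in the product $(D\cap F)\times D^2$. Near $D$, pull back the connection by a tubular projection and add a $1$-form that vanishes along $D$ and whose differential there is an area form on the normal bundle. Near $D\cap F$ the product connection is already of this kind, so a partition of unity gives a prequantum form near $D\cup F$. This neighbourhood is a symplectic cycle, in which $D$ and $F$ are orthogonal and form a configuration for a compatible $J$.

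Let $e$ be the product of the defining sections, which is a section of $h^*L$. Then $|\db e|=O(|e|)$. In the trivialization $e/|e|$, the Liouville field of the connection form is therefore $-\nabla\log|e|+O(1)$. Since $|\nabla\log|e||\to\infty$ near $D\cup F$, the set $A=\{|e|\leq\delta\}$ has concave boundary for small $\delta$.

If $m=2$, perform contact $(+1)$-surgery on a Legendrian unknot with $tb=-3$ and $rot=0$, in a Darboux ball of $\partial A$. The result is overtwisted since the knot is stabilized, and there is a Weinstein cobordism $T$ from it to $\partial A$ (see \cite{OS}). We have $T\simeq\partial A\vee S^2$, with $c_1(T)=0$ on the sphere, so all the data extend over $T$. We insert the double of $T$ along $\partial A$, which is a bordism, and add $T$ to $A$.

\emph{Step 2: surgery.} Let $K'$ be the circle bundle of $L$ in case (a), and the circle bundle of $L\otimes\beta^*\OO(-1)$ over $K\mi K_0$ in case (b). The sections lift $M\mi A$ to $K'$, and by (C3) we make the lift $m$-connected. Then $h$ is bijective on $\pi_1$, because on both sides one kills the meridians.

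For a divisor $D$ in $M$, the Thom isomorphism gives an exact sequence
\[
H_{j-1}(K,D)\to H_j(K',M\mi D)\to H_j(K,M)\to H_{j-2}(K,D)
\]
with coefficients in $\Z\pi_1(K)$. In case (a) this shows that $h$ is $m$-connected. In case (b) apply the corresponding sequence three times: to $D\cap F\subset D$, to $D\mi F\subset M\mi F$, and to $F\subset M$.

\emph{Step 3: the $h$-principle.} Summing with $S^m\times S^m$ increases $(-1)^mo(M)$ by $1$, so we can make this number positive. Remove that many balls from $M\mi A$, and identify each with $\cP(\gamma_0)$. By (\ref{defect}) the complex structure extends over the rest. Theorem \ref{em} makes the rest a Liouville cobordism, which we glue to $A$ after rescaling and inserting a piece of symplectization. The connection extends as $d-i\lambda$.
\end{proof}

The following form of Donaldson's theorem \cite{Don} is proved in the appendix.

\begin{prop}\label{don}
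Let $V^{2m}$ have a prequantum form on $L$, and let its boundary consist of standard ends. After lengthening the ends, for large $k$ there is an adapted flag $(x_0,\dots,x_m)$ of $L^k$ which is a configuration, and for which each pair $(V^{(r)},V^{(r+1)})$ is $(m-r-1)$-connected.

Suppose moreover that $V$ is a $J$-holomorphic submanifold of an almost K\"ahler manifold to which the prequantum form extends, and fix finitely many closed $J$-holomorphic submanifolds of the latter, of dimension at most $2m$ and away from the ends. Then $x$ can be taken to restrict on each of them to a flag with the corresponding properties. On each of these manifolds, it can be added to any $J$-holomorphic configuration whose proper strata are among the given submanifolds.
\end{prop}

\subsection{Closing ends}

\begin{prop}\label{close}
Let $V^{2m}$ have a prequantum form on $L$. Let $x$ be a flag of $L^k$ in a configuration, adapted to some ends and equal to $(1,0,\dots,0)$ near the rest of $\partial V$. Let $Q^{2m}$ be closed, with a flag that is a configuration and a prequantum form on the bundle of that flag. Suppose that $Q_0$ is a point and that $Q_1$ is connected of genus $g$. Assume the following for each of the adapted ends.
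\begin{itemize}
\item[$(*)$] It is a sphere whose page is an $A_\mu$ Milnor fiber, and $\mathcal T$ extends to a Liouville bundle $\cP$ over a surface of genus $g$, whose monodromy group contains the $\mu$ standard Dehn twists.
\end{itemize}
Then the bundles $\cP$ can be glued to $V*Q$, giving a manifold $S$ with these properties.
\begin{itemize}
\item[(i)] $S$ has a prequantum form on $L$, equal to $(\omega_V+\omega_Q)/(k+1)$ on $V*Q$.
\item[(ii)] If $V*Q\to V$ is (homologically) $w$-connected, with $w\leq m$, then so is the map from $S$ to $V$ with these ends filled by balls.
\item[(iii)] Standard ends satisfy $(*)$ whenever $g\geq1$. If in this case $V$ and $Q$ are complex cycles, the latter over $\PP^m$, then $S$ is a complex cycle. It is obtained from the fiber product $V^+*Q$ by a bordism supported over the balls.
\end{itemize}
\end{prop}
\begin{proof}
(i) The tensor product connection is a connection on $L^{k+1}$ over the join, and it induces one on $L$. Near an adapted end the join is $\{(p,q):q\in Q_1,\ \sigma(p)=\psi(q)\}$, where $\psi=\varepsilon y_0/y_1$. The set $\Sigma=\psi^{-1}(D^2)$ is the complement in $Q_1$ of a small disc around $Q_0$.

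Let $\lambda_Q$ be the connection form of $Q$ in the trivialization given by $y_1$. It is positive on $\partial\Sigma$, as in Step 1 above. So the new boundary is $Y(\Sigma)$, where $\lambda_\Sigma$ is the sum of $\psi^*\lambda_{D^2}$ and a positive multiple of $\lambda_Q$. We glue in the Liouville filling $\cP$ and extend the connection as $d-i\lambda$.

(ii) By a pushout it is enough to show that $\cP'=\cP\cup(\partial P\times\mathrm{Cone}\,\Sigma)$ is $(m-1)$-connected. Since $\Sigma$ retracts to a wedge of circles and $(P,\partial P)$ is $(m-2)$-connected, $\cP'$ is obtained from $P$ by attaching cells of dimension $\geq m$. The fiber $P$ is homotopy equivalent to the wedge of its $\mu$ vanishing spheres. Each of them is the difference between a disc meeting it once and the image of that disc under the Dehn twist. Parallel transport of the disc around a loop in $\Sigma$ shows that this difference is null-homotopic in $\cP'$.

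(iii) Take $\cP=\cP(\gamma_1)$, using (\ref{comm}). Extend $x$ over each ball by $(\sigma,1,0,\dots,0)$. The part of $V^+*Q$ over the ball is then $\cP(\gamma_0\circ\psi)$, which is framed bordant to $\cP(\gamma_1)$ relative to the boundary.

The collar of the end is a symplectic hypersurface of $\C^m\times\C$. By the last statement of Lemma \ref{join}, the complex cycle structure on the collar of $Y(\Sigma)$ is the one it has as a symplectic hypersurface of $\C^m\times\Sigma$. This remains so as $\lambda_\Sigma$ is scaled up, after which the structure extends over $\cP(\gamma_1)$.
\end{proof}

\section{Towers}\label{s5}

\subsection{Definition and first examples}

We call a space of dimension $2r$ over $\PP^m$ \emph{projective} if its map to $\PP^\infty$ is homologically $r$-connected. Complete intersections, even singular ones, are projective by the Lefschetz theorem. If $Z'\subset Z$ are projective of dimensions $2r-2$ and $2r$, the pair is homologically $(r-1)$-connected. If they are manifolds and $Z'$ is the transverse zero set of a section of $\OO(1)$, the Thom isomorphism shows that $Z\mi Z'$ is homologically $(r-1)$-connected.

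\begin{dfn}
A \emph{model} is a compact connected symplectic manifold $W^{2m}$, bounded by spherical ends, together with the following data.
\begin{itemize}
\item A structure of complex cycle over $\PP^m$ with a bundle $T\PP^m+\eta$. The map is constant near each end and has degree one, and $[\omega]$ is a positive multiple of $c_1(\OO(1))$.
\item A configuration whose strata, including $W$, are projective. One of its chains is the pull-back of linear coordinates $(y_m,\dots,y_0)$, with $y_m\neq0$ on the ends and with $B_r$ simply connected for $r\geq2$.
\end{itemize}
A \emph{tower} is a closed model. Its \emph{genus} is the genus of $Q_1$.
\end{dfn}

In a tower $Q_0$ is a point, each $B_r$ is $(r-1)$-connected, and each $Q_r$ is again a tower. A model has an invariant $v(W)$, defined by $\eta$ as in section \ref{s2}.

\begin{lemma}\label{modify}
Let $W$ be a model with a further flag of $\OO(d)$, adapted to some standard ends, with $x_0\neq0$ on the other ends. Let $Q$ be a tower of the same dimension, of positive genus if there are adapted ends. Forming $W*Q$ and closing the adapted ends gives a model, with invariants $v_i(W)+d^{2i}v_i(Q)$.
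\end{lemma}
\begin{proof}
The configuration and the tangent bundle are given by Lemma \ref{join} and Proposition \ref{close}. The strata are projective by the homological form of Lemma \ref{conn} and Proposition \ref{close}(ii). For the fundamental groups, apply the same two results with $w=2$ to the complements of hyperplanes. We can take $i_1=j_1=1$, and $i_r=0$, $j_r=2$ for $r\geq2$.
\end{proof}

Start from $\PP^m$ with several generic algebraic flags. We see that towers can be \emph{added}, which adds normal invariants and genera. They can also be \emph{rescaled}, which multiplies $v_i$ by $d^{2i}$.

\paragraph{Torus knots.}
Our first towers are symplectic versions of Petrie's degree-one maps \cite{Pet}. Fix coprime $p,q\geq2$. For $c=1,\dots,l$ choose a linear form $s_c$ and a form $f_c$ of degree $pq$ on $\PP^m$, whose zero sets are smooth and cross normally. Consider the family of curves
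\[
\xi_c^p-\zeta_c^q=f_c,\qquad (\xi_c,\zeta_c)\in\OO(q)\oplus\OO(p),
\]
completed by a section at infinity $\{w_c=0\}$. This section has normal bundle $\OO(-1)$. The fiber product $\mathcal E\to\PP^m$ of the $l$ families is a projective manifold. We give it a K\"ahler class in the span of $\OO(1)$ and the divisors $\{w_c=0\}$.

The line bundle of which $s_cw_c$ is a section is trivial along $\{w_c=0\}$. Choose a smooth section $e_c$ of it, non-zero exactly on a tubular neighbourhood of $\{w_c=0\}$, such that $e_c/w_c$ maps each punctured normal disc diffeomorphically onto the punctured fiber of $\OO(1)$. For small $\varepsilon$ set
\[
R=R(p,q,l)=\{s_cw_c=\varepsilon e_c\text{ for all }c\}\subset\mathcal E.
\]

\begin{lemma}\label{petrie}
$R$ is a tower of genus $l(p-1)(q-1)/2$, with $v_i(R)=-l(p^{2i}-1)(q^{2i}-1)$. Any algebraic flags whose members cross each other and the $s_c,f_c$ normally can be included in its configuration.
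\end{lemma}
\begin{proof}
The pulled back divisors and the $\{w_c=0\}$ cross normally in $\mathcal E$. Near a point where $s_c=w_c=0$ the $c$-th equation reads $(s_c/e_c)w_c=\varepsilon$, and elsewhere it is a small perturbation of a transverse holomorphic equation. As in Lemma \ref{join}, $R$ is symplectic and the flags form a configuration. Since $R$ avoids $\{w_c=0\}$, its symplectic class is a multiple of $c_1(\OO(1))$, and
\[
\eta=l\,(\OO(p)+\OO(q)-\OO(pq)-\OO(1)).
\]

The fiber of $R\to\PP^m$ over a point is a product, with one factor for each $c$ such that $s_c=0$. This factor is a curve minus a disc, and it is contractible if $f_c=0$. So over a stratum $Z$ of complex dimension $z$, the $k$-th direct image of a constant sheaf of fields, $k\geq1$, is a sum of local systems extended by zero. They live on the smooth affine varieties $Z\cap\{s_c=0\neq f_c,\ c\in I\}$ with $|I|=k$, so their cohomology vanishes in degrees $<z-k$. By the Leray spectral sequence the preimage of $Z$ is projective. Finally, when $z\geq2$ a loop in a fiber can be moved into a contractible fiber, within the complement of a hyperplane. This gives the condition on $\pi_1$.
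\end{proof}

We write $T=R(2,3,1)$. It has genus one, and all its invariants $v_i$ are negative. The rest of the section is devoted to cancelling them.

\subsection{Raising the dimension}

We first show that the obstruction to extending a tower can be concentrated at a multiple point of a hypersurface.

\begin{lemma}\label{local}
Let $m\geq3$, let $Q'$ be a tower of dimension $2m-2$, and let $\nu\in[\PP^m,G/U]$ extend its normal invariant. There is an integer $\kappa$ with the following property. Fix a K\"ahler form on $\PP^{m-1}$, and a smooth hypersurface $G\subset\PP^{m-1}$ of degree $\kappa$ transverse to the coordinate flag. Put $\Gamma=\PP^{m-1}*Q'$, for any sufficiently small $\varepsilon$. Then there is a symplectic manifold $V$ with standard ends such that:
\begin{itemize}
\item $V$ is a complex cycle over $\PP^m$, $V^+$ represents $\nu$, and $\Gamma$ is the preimage of a hyperplane, as a symplectic manifold and as a complex cycle;
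\item there is a symplectic divisor $C\subset V$, equal to $\{\sigma=0\}$ near the ends, meeting $\Gamma$ transversely and positively in $G*Q'$;
\item $V\mi\Gamma$ is $(m-1)$-connected, and $C\mi\Gamma$ is homologically $(m-2)$-connected.
\end{itemize}
\end{lemma}
\begin{proof}
By (C2), $\nu$ is represented by a cycle in which the preimage of a hyperplane is $Q'$. Proposition \ref{create}(a) gives a manifold $V_0\supset Q'$ with standard ends, and by Step 2 of its proof $V_0\mi Q'$ is $(m-1)$-connected. Complete the flag of $Q'$ by the section $y_m$ that cuts out $Q'$, with the other sections vanishing near the ends. Let $s$ be the first section, of degree $k$, of a flag given by Proposition \ref{don}. It forms a configuration together with $y$, and all the strata are projective. We take $\kappa=k+1$.

Extend the K\"ahler form to $\PP^m\supset\{z_m=0\}$, and extend the equation of $G$ to a generic form $f$. Let $V=\PP^m*V_0$. It is the graph of a map on $V_0$, and it has the same ends. By Lemma \ref{join} the sections $z_m$, $s$, $f$ form a configuration on $V$, and $\{z_m=0\}=\Gamma$. Let $\varrho$ be equal to $1$ near $\Gamma$ and to $0$ near the ends, and for small $\delta$ put
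\[
C=\{z_ms=\delta\varrho f\}.
\]
Near $\{z_m=s=0\}$ this is a regular holomorphic equation in variables with independent complex linear derivatives. So $C$ is symplectic, as in Lemma \ref{join}, and it meets $\Gamma$ positively in $\{z_m=f=0\}=G*Q'$.

It remains to show that $C$ and $G*Q'$ are projective. For $G*Q'$ this is Lemma \ref{conn}. Put $D=Q'\cap\{s=0\}$. Then $\{z_m=s=f=0\}=G*D$ is projective by the case $Q_0=\emptyset$ of that lemma, with $i_r=m-2-r$ and $j_r=r-1$. So the pair $(D,G*D)$ is homologically $(m-3)$-connected. The union $\Gamma\cup\{s=0\}$ is projective by Mayer--Vietoris. It is obtained from $C$ by collapsing a circle over each point of $D\mi(G*D)$, and this collapse is therefore homologically $(m-1)$-connected.
\end{proof}

\begin{prop}\label{extend}
Let $m\geq3$ and let $Q'$ be a tower of dimension $2m-2$ whose normal invariant extends to $\PP^m$. There is $\kappa$ such that for every $e\geq1$ there is a tower $Q$ of dimension $2m$ with
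\[
v_i(Q)=e^m\,v_i(Q')+(e\kappa)^{2i}\,v_i(T)\qquad\text{for }2i<m.
\]
\end{prop}
\begin{proof}
Take $\kappa$ from Lemma \ref{local} and put $d=e\kappa$. Let $f_0$ be the sum of the $\kappa$-th powers of $m$ generic forms of degree $e$. The hypersurface $H=\{f_0=0\}$ has $e^m$ ordinary points $p_c$ of multiplicity $\kappa$, and is smooth elsewhere. Blow up these points. On the resulting K\"ahler manifold the following form a configuration, by Bertini's theorem:
\begin{itemize}
\item the exceptional divisors $E_c$;
\item for each $c$, the flag of $\OO(1)(-E_c)$ given by $m$ generic linear forms vanishing at $p_c$;
\item the chain formed by the proper transform of $H$ and generic forms $f_1,\dots,f_m$ of degree $d$;
\item a generic linear flag.
\end{itemize}
We cut off all but the first section of the $c$-th flag near the other exceptional divisors.

For each $c$ in turn, take the join with $Q'$ along the $c$-th flag. This replaces $E_c$ by a copy of $\Gamma$ with normal bundle $\OO(-1)$, which meets the divisor coming from $H$ in $G*Q'$. Here $G$ is the projectivized tangent cone of $H$ at $p_c$. Form the Gompf sum with the pair $(V,C)$ of Lemma \ref{local}. Call the final pair $(W,C_W)$.

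We check that $W$ is a model. The tangent bundles of the pieces, taken with logarithmic poles along $\Gamma$, are pulled back from the blow-up and from $\PP^m$, and these identifications agree along $\Gamma$. The sum of the blow-up with copies of $\PP^m$ along the $E_c$ is again $\PP^m$. So $W$ is a complex cycle of degree one over $\PP^m$, with $\eta$ equal to $e^m$ times the bundle of $\nu$.

Topologically, the $c$-th step is the join along a linear flag outside a small ball around $p_c$. The ball is replaced by $V\mi\Gamma$, and its intersection with $H$ is replaced by $C\mi\Gamma$. Regard the ball, or this cone, as a deepest block in the proof of Lemma \ref{conn}. By the last item of Lemma \ref{local}, that proof shows that all strata stay projective, including those of the linear flags through the remaining points. It also shows that the complements of hyperplanes stay simply connected.

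In particular $H^2(W;\Z)=\Z$, since $m\geq3$. So $[\omega]$ is a multiple of $c_1(\OO(1))$, and $C_W$ is cut out by a section $x_0$ of $\OO(d)$. After rescaling and cutting off near the ends, $(x_0,f_1,\dots,f_m)$ is a flag adapted to all of them. Now apply Lemma \ref{modify} with the tower $T$.
\end{proof}

\subsection{The top degree}

When $2i=m$ the two terms in Proposition \ref{extend} would have the same order. We then need multiple points on divisors of degree one, and we find them in the towers $R(p,q,l)$.

Let $m=2i$, let $I\subset\{1,\dots,l\}$ have $i$ elements, and let $z\in\PP^m$ be a point where $s_c=f_c=0$ for all $c\in I$. These $m$ functions are coordinates at $z$. A hyperplane $H$ through $z$ is \emph{special} at $z$ if all the coefficients of its differential in these coordinates are non-zero. Near the point $\xi_c=\zeta_c=0$ over $z$, the tower $R$ is K\"ahler, with coordinates $(\xi_c,\zeta_c)_{c\in I}$. There the preimage $\hat H$ of $H$ has the isolated singularity
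\begin{equation}\label{sing}
\sum_{c\in I}b_c(\xi_c^p-\zeta_c^q)+(\text{terms of higher weight})=0,\qquad b_c\neq0 .
\end{equation}
At every other point of $\mathcal E$ over $z$, the pull-back of $H$ crosses the $\{s_c=0\}$ and $\{w_c=0\}$ normally. Thus the proof of Lemma \ref{petrie} allows flags beginning with such hyperplanes, provided that all crossings away from the special points are normal and no other member of a flag contains a special point. The flags form a configuration away from the singular points, and the same Leray argument shows that $\hat H$ is projective.

\begin{prop}\label{top}
For every $i\geq1$ there is a tower of dimension $4i$ with $v_i>0$.
\end{prop}
\begin{proof}
\emph{The case $i\geq2$.} Choose $\nu\in[\PP^m,G/U]$, trivial on $\PP^{m-1}$, with $v_i(\nu)+v_i(T)>0$. Let $\kappa$ be given by Lemma \ref{local} for $\nu$ and $Q'=\PP^{m-1}$, and take $p,q>\kappa$. For each of the $\binom li$ subsets $I$, choose a point $z_I$ as above and a generic hyperplane $H_I$ through it. Complete each $H_I$ to a flag by generic linear forms.

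The singularity (\ref{sing}) has multiplicity $>\kappa$. Add to its equation a small generic homogeneous polynomial of degree $\kappa$, cut off inside a Milnor ball. The divisor stays symplectic, and by Bertini's theorem its only singularity is now an ordinary point of multiplicity $\kappa$ with generic tangent cone $G$. Blow up this point and take the Gompf sum with a rescaled copy of $(V,C)$. This is possible because $\Gamma$ is here $\PP^{m-1}$ with a K\"ahler form, and cohomologous K\"ahler forms are related by an isotopy preserving $G$.

Inside the Milnor ball, the cone has been replaced by the Milnor fiber of (\ref{sing}), with the Milnor fiber of the ordinary point replaced in turn by $C\mi\Gamma$. This space is homologically $(m-2)$-connected, so the divisor stays projective. As in Proposition \ref{extend} we obtain a model. Apply Lemma \ref{modify}, with the tower $T$, to each of the flags. The result is a tower with
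\[
v_i=-l(p^m-1)(q^m-1)+\binom li\big(v_i(\nu)+v_i(T)\big),
\]
which is positive for large $l$.

\emph{The case $i=1$.} Take $p=2$ and a large $q\equiv1\pmod{24}$. The Milnor fiber $P$ of $\xi^2-\zeta^q$ is framed by the Poincar\'e residue. Its monodromy is a product of $q-1$ Dehn twists, which preserve the framing and are conjugate in the group that they generate. By a theorem of Randal-Williams \cite{RW}, the framed mapping class group of a surface of large genus has abelianization $\Z/24$. Hence the monodromy is a product of $g$ commutators in this group, for some $g$. Adding trivial commutators, we may assume that all the twists occur among the entries. This gives a Liouville bundle $\cP$ as in $(*)$, whose vertical tangent bundle is framed.

Choose $2q$ generic lines $H_j$ and $l$ generic linear forms $s_c$, and put $f_c=H_1\cdots H_{2q}+s_cr_c$ with $r_c$ generic. Then $H_j$ is special at each of its intersections with the lines $s_c=0$. So the curves $\hat H_j\subset R(2,q,l)$ have $2ql$ singular points in all, each with equation $\xi^2=\zeta^q$.

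A small sphere around such a point is of contact type. It meets $\hat H_j$ in the binding of the Milnor open book, which supports the contact structure (\cite{Gir}, \cite{CNP}). Adding to the Liouville form the differential of a function vanishing on $\hat H_j$, we replace the Liouville field along $\hat H_j$ by its tangential part, which is still transverse to the sphere. Removing the ball and attaching a piece of symplectization then gives an end with $\hat H_j=\{\sigma=0\}$.

Complete each $H_j$ to a flag, take the join with the sum of $g$ copies of $T$, and close the ends by Proposition \ref{close}. On each end the trivialization of the determinant bundle is homotopic to the one given by the framing of the page and by $d\sigma$, because $H^1(S^3)=0$. It therefore extends over $\cP$. So $c_1$ is the same multiple of $c_1(\OO(1))$ as it would be for generic lines $H_j$. Stable complex bundles on a $4$-complex are determined by their Chern classes, so the result is a complex cycle over $\PP^2$, and it is a tower as in Lemma \ref{modify}.

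For generic lines, each $\cP$ would be replaced by a Lefschetz fibration with $q-1$ critical points. Thus each singular point lowers $c_2$ by $q-1$. Since $v_1=c_1^2-2c_2-3$, we get
\[
v_1=-3l(q^2-1)-48qg+4ql(q-1)=l(q-1)(q-3)-48qg .
\]
The number $g$ does not depend on $l$, so this is positive for large $l$.
\end{proof}

\begin{thm}\label{neutral}
For every $n$ there is a tower of dimension $2n$ and positive genus whose normal invariant is zero in $[\PP^n,G/O]$.
\end{thm}
\begin{proof}
Let $\mathcal C_m\subset\R^{\lfloor m/2\rfloor}$ be the convex cone spanned by the vectors $v(Q)$ of the towers of dimension $2m$. We show by induction that it is the whole space. It suffices to show that it is dense.

For $m\geq3$, let $e\to\infty$ in Proposition \ref{extend}, after replacing $Q'$ by a multiple. This shows that the projection of $\mathcal C_m$ to the coordinates with $2i<m$ is dense, hence onto. For $m\leq2$ there are no such coordinates. If $m$ is odd we are done. If $m$ is even, rescale $T$ and the tower of Proposition \ref{top} with $d\to\infty$. The closure of $\mathcal C_m$ then contains both directions of the last coordinate axis, which completes the induction.

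So $-v(T)$ is a non-negative rational combination of invariants of towers. Clearing denominators and adding gives a tower of positive genus with $v=0$. A multiple of it has trivial normal invariant in $[\PP^n,G/O]$.
\end{proof}

\section{Existence of symplectic and log-symplectic structures}\label{s6}

Let $X^{2n}$ be closed, connected and stably complex, and fix a tower $Q$ as in Theorem \ref{neutral}. Let $K$ be homotopy equivalent to $X$, and let $L$ be a line bundle on $K$ with $c_1(L)=a$. We consider two operations on cycles over $K$, which we call \emph{twists}.
\begin{itemize}
\item Take the transverse fiber product with $Q$, using a map $x:K\to\PP^n$ that induces a power $L^k$. This replaces $E$ by $E+x^*\eta$.
\item Replace $E$ by $E+2j(\bar L-L)$, using the real isomorphism $L\oplus L\cong\bar L\oplus\bar L$.
\end{itemize}
Twists are well defined on bordism classes, and commute with passing to zero sets and to fibers. By the choice of $Q$, they do not change the ordinary normal bordism class of a degree-one normal map to $X$. For a flag $(x_0,\dots,x_m)$ of $L^k$, the join with $Q_m\subset Q$ represents the first twist.

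\begin{prop}\label{induction}
Let $M$ be a closed cycle over $K$ of dimension $2m$, with $2\leq m\leq n$.
\begin{itemize}
\item[(a)] If $a^m[M]>0$, then after finitely many twists $M$ is bordant to a symplectic cycle $S$ with $S\to K$ $m$-connected.
\item[(b)] Let $\beta:K\to S^2$ be a fibration and $b=c_1(\beta^*\OO(1))$. If $a^{m-1}b[M]>0$ and $a(a-b)^{m-1}[M]>0$, then the same holds, and a regular fiber $F$ of $S\to S^2$ is a symplectic divisor with $F\to K_0$ $(m-2)$-connected.
\end{itemize}
\end{prop}
\begin{proof}
We argue by induction on $m$. It suffices to reach situation (a), respectively (b), of Proposition \ref{create}. Indeed, that proposition then gives $V$, and Proposition \ref{don} gives an adapted flag which forms a configuration together with $F$. Take the join with $Q_m$ and close the ends. By Proposition \ref{close} the result $S$ is a symplectic cycle, bordant to a twist of $M$, with the symplectic fiber $F*Q_m$. The connectivity statements follow from Lemma \ref{conn} and Proposition \ref{close}(ii).

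Let $D\subset M$ be a transverse zero set dual to $a$ in case (a), and to $a-b$ in case (b). In case (b) let $F$ be a regular fiber transverse to $D$.

Suppose first that $m=2$. Using (C2), make the surface $D$ connected. In case (b) the map $D\to S^2$ has positive degree, so after a homotopy $D\cap F$ consists of positive points. Make $F$ connected by surgeries away from $D$. The class $a$ is positive on both surfaces. After a twist of the second kind with large $j$, each of them therefore has $c_1\leq\chi$, and we add trivial handles to achieve equality. By (C1) the surfaces are then complex cycles, and they carry prequantum forms. There is no compatibility condition at the points of $D\cap F$, because $SO/U$ is simply connected.

Now let $m\geq3$. The cycle $D$ satisfies the hypotheses in dimension $2m-2$. By induction and (C2) we may assume that it satisfies the conclusion. This completes case (a).

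In case (b) we still have to make $F$ symplectic. It is a cycle over $K_0$, and it is in situation (a) with respect to the divisor $D\cap F$. By Proposition \ref{create} and (C2) we may assume that $F=V_F^+$, where $V_F$ is a symplectic cycle with standard ends that agrees with $D$ along $D\cap F$. By Step 1 in the proof of Proposition \ref{create}, $D$ and $V_F$ are $J$-holomorphic submanifolds of a common almost K\"ahler manifold. So Proposition \ref{don} gives a single flag on $D\cup V_F$, compatible with the divisor $D\cap F$.

Extend this flag over the balls, and then extend it to a map $M\to\PP^n$ inducing $L^k$ and transverse to $Q$. In the corresponding twist of $M$ the divisor is $D*Q_{m-1}$ and the fiber is $V_F^+*Q_{m-1}$. The first is a symplectic cycle by Lemma \ref{join}. The second becomes one after a bordism away from the first, by Proposition \ref{close}. Their structures agree on the intersection $(D\cap F)*Q_{m-1}$, and Lemma \ref{conn} and Proposition \ref{close}(ii) give the required connectivity. So we are in situation (b).
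\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
After rescaling, $a=c_1(L)$ for a line bundle $L$. Apply Proposition \ref{induction}(a) to the identity of $X$, and rescale the form. The last statement follows from Theorem \ref{kreck}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
An oriented log-symplectic manifold is stably complex (see \cite{Kla}). In Cavalcanti's theorem \cite{Cav} the class $b$ is dual to a closed submanifold, and $a$ can be approximated by a rational class. The cohomological condition is unaffected by summing with $S^n\times S^n$, since $n\geq3$. So is the existence of a stable complex structure, because the top cell of $S^n\times S^n$ is attached by a Whitehead product and $SO/U$ is an $H$-space. This proves necessity.

For the converse, we first note that a multiple of $b$ is induced by a map $X\to S^2$. We may assume that $b$ is integral with $b^2=0$, and then the map exists on the $4$-skeleton. The further obstructions have coefficients in the finite groups $\pi_j(S^2)\cong\pi_j(S^3)$, $j\geq4$. A self-map of $S^2$ of degree $N$ acts on these groups as multiplication by $N^2$, so the obstructions can be killed one after another. Replace the map by a fibration $\beta:K\to S^2$.

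Changing the sign of $b$ we get $a^{n-1}b>0$, and adding a large multiple of $b$ to $a$ we get $a(a-b)^{n-1}>0$. By Proposition \ref{induction}(b) and Theorem \ref{kreck}, $X$ is stably diffeomorphic to a symplectic manifold $S$ containing a closed symplectic divisor $F$ with trivial normal bundle. A neighbourhood of $F$ is a symplectic product $F\times D^2$. Following \cite{Cav}, multiply the Poisson structure of $D^2$ by a function which equals $1$ near the boundary and vanishes transversely on a circle. This gives a log-symplectic structure on $S$, with singular locus $F\times S^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $S$ be as in the two proofs above. Choose a flag of $L^k$ on it by Proposition \ref{don}, compatible with $F$ in the log-symplectic case. Let $S_N$ be the join of $S$ with the sum of $N$ copies of $Q$. It has all the properties of $S$ that we used. If $Q$ has genus $g$ then $c_1(\eta)=-2g\,c_1(\OO(1))$, so $\chi(S_N)=c_n(TS+Nx^*\eta)[S]$ is a polynomial in $N$ with leading term $(-2gkN)^na^n[X]/n!$. By (C1) the difference $\chi(S_N)-\chi(X)$ is even. Hence $\chi(S_N)=\chi(X\#r_N(S^n\times S^n))$ with $r_N\to\infty$, and the second part of Theorem \ref{kreck} applies.
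\end{proof}

\appendix
\section{Flags adapted to a concave boundary}

We prove Proposition \ref{don}. The estimates in a thin layer are in the spirit of the construction of open books by Giroux and Mohsen (\cite{Gir}).

\paragraph{Setup.}
Write the lengthened ends as $[-1,m+1]\times Y$, with $\lambda=\rho\alpha$ and $\rho=e^r$, and let $\xi=\ker\alpha$. Extend $\sigma$ from $Y$ independently of $r$. The Reeb field is tangent to the binding $\partial P=\{\sigma=0\}$. So we can take $J$ cylindrical on the ends, with $d\sigma$ complex linear along $\sigma=0$. Then $|\db\sigma|=O(|\sigma|)$. The sections
\[
u_i=e^{-k(\rho-e^i)},\qquad i=0,\dots,m,
\]
of $L^k$ satisfy $\nabla u_i=-2ku_i\,\partial\rho$. They are holomorphic, and their derivatives vanish on $\xi$.

Sections $t$ of a sum of copies of $L^k$ are \emph{approximately holomorphic} if $|\nabla^jt|=O(k^{j/2})$ for $j\leq2$ and $|\nabla^j\db t|=O(k^{j/2})$ for $j\leq1$. Such sections can be perturbed, by an arbitrarily small amount in these norms, to be uniformly transverse along a given compact real submanifold (\cite{Don}, \cite{Aur}, and \cite{Moh} for submanifolds; the proofs are local). This means that for some $c>0$ independent of $k$, wherever $|t|<c$ the derivative along the submanifold has a right inverse of norm at most $1/(c\sqrt k)$. On a real hypersurface of a $J$-holomorphic submanifold the same then holds for the derivative along the complex tangencies (\cite{Moh}, Section 2).

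Applying this finitely many times, choose $t_0,\dots,t_m$ so that every $(t_0,\dots,t_i)$ is uniformly transverse along $V$, along the given closed submanifolds, along the levels $\{j\}\times Y$ for $j=0,\dots,m$, and along $\{0\}\times\partial P$. Put $\varphi_0=\sigma$, put $\varphi_i=1$ for $i\geq1$, and define
\[
x_i=\varphi_iu_i+t_i .
\]
We cut off the first term for $r\in[i+\frac14,i+\frac12]$, where it is exponentially small. We cut off the second for $r\in[i-\frac12,i-\frac14]$. Away from the ends $x=t$.

\paragraph{Transversality.}
Fix $i$ and write $x=(x_0,\dots,x_i)$, $u=u_i$ and $\varphi=\varphi_i$. We claim that wherever $|x|$ is less than a small constant, $\nabla x$ has a right inverse of norm $O(k^{-1/2})$. At such a point $|\varphi u|=O(1)$, so $|\db x|=O(1)$, and $x_j=t_j$ for $j<i$. Choose a small constant $\delta$ and a large constant $A$. There are three ranges.
\begin{itemize}
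\item If $u\leq1/k$, or away from the ends, then $\nabla x=\nabla t+O(1)$ and the claim holds.
\item If $u\geq A\sqrt k$, then $i=0$ and the point is near the binding. On $\xi$ we have $\nabla x=u\,d\sigma+O(\sqrt k)$, and the first term dominates.
\item Otherwise the point is within $O(k^{-1}\log k)$ of the level $r=i$, so the estimates along that level apply to it.
\end{itemize}
In the last range, suppose first that $|\varphi u|\geq k^{-1/4}$. The derivative of $x_i$ in the direction $\partial_r$ is then at least of order $k^{3/4}$. The derivative of $x_i$ along $\xi$, and all derivatives of the other components, are $O(\sqrt k)$. Since $(t_0,\dots,t_{i-1})$ is uniformly transverse along $\xi$, the claim holds.

Suppose next that $|\varphi u|\leq k^{-1/4}$. Then $(t_0,\dots,t_i)$ is small, and on $\xi$ the derivatives of $x$ and $t$ differ only by $u\,d\varphi$. This is harmless if $i\geq1$ or if $u\leq\delta\sqrt k$. In the remaining case $|\sigma|=O(k^{-3/4})$, so the point is within $o(k^{-1/2})$ of $\{0\}\times\partial P$. On the complex tangencies of the binding, extended to a nearby subbundle of $\xi$, we have $u\,d\sigma=o(1)$, and $t_0$ is uniformly transverse there. This proves the claim.

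In every case the normalized derivatives are uniformly independent, and their antilinear parts tend to zero. By Remark \ref{adjust} the sections form a configuration, also together with the given ones. They have no common zero, for dimension reasons. Near the boundary we multiply $x_0$ and $x_1$ by nowhere zero functions and cut off the other sections, which makes the flag adapted.

\paragraph{Connectivity.}
We use the Morse theory of $|x|^2$, before this last adjustment, as in \cite{Don} and \cite{Aur}. For $r\leq i-\frac12$ the function $|x|^2$ is strictly decreasing in $r$ away from its zeros. So its downward flow does not leave $V$.

Consider a critical point with $x\neq0$. By the claim, $|x|$ is bounded below there. If $i\geq1$ we have $|\db x|=O(1)$ and $|\nabla\db x|=O(\sqrt k)$. The same holds if $i=0$. Indeed, criticality gives $|\nabla x|=O(|\db x|)=O(1+|\sigma u|)$. The derivative in the direction $\partial_r$ then forces $|\sigma u|=O(k^{-1/2})$, and the derivative along $\xi$ forces $u=O(\sqrt k)$.

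Criticality also gives $\langle\nabla x,x\rangle=O(|x|)$. Let $\Theta$ be the complex subspace on which $\partial x$ takes values in $\C x$. It has codimension at most $i$, and $\nabla x=O(1)$ on it. For a unit vector $w\in\Theta$, the curvature of $L^k$ gives
\[
\mathrm{Hess}|x|^2(w,w)+\mathrm{Hess}|x|^2(Jw,Jw)=-2k|x|^2+O(\sqrt k\,|x|)+O(1)<0 .
\]
Every real subspace of dimension greater than $m+i$ contains a complex line of $\Theta$. So the critical points, and those of a small Morse perturbation, have index at least $m-i$. Hence $(V,V^{(i+1)})$ is $(m-i-1)$-connected for every $i$, and therefore so is $(V^{(i)},V^{(i+1)})$. On the closed submanifolds we have $x=t$, and the same argument applies. \qed

\end{document}
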